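\documentclass[12pt, a4paper]{amsart}

\usepackage[hmargin=30mm, vmargin=25mm, includefoot, twoside]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hypertexnames=false]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{introcor}[introthm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\def\RR{\mathbb{R}}
\def\H{\mathcal{H}}
\def\U{\mathcal{U}}
\def\Prob{\mathrm{Prob}}
\def\supp{\mathrm{supp}}
\def\cen{\mathrm{cen}}
\def\CAT{\mathrm{CAT}(0)}

\begin{document}

\title{Property A and exactness in nonpositive curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every CAT(0) space of coarse bounded geometry has Property~A. In particular, every CAT(0) group is exact and coarsely embeds into Hilbert space. The proof needs only a coarse convexity inequality for distance functions, so it also covers Helly groups, systolic groups, and Busemann and bolic spaces of coarse bounded geometry. All these spaces have Hilbert compression at least $1/2$ and at most cubic dimension growth. We also prove, without local finiteness, that a group acting on a CAT(0) complex with finitely many shapes is exact whenever its vertex stabilisers are. As applications, the Roe algebra of a CAT(0) group agrees with both its quasi-local algebra and its maximal version, and all two-dimensional Artin groups are exact.
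\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Yu introduced Property~A as a non-equivariant form of amenability which forces a coarse embedding into Hilbert space, and with it the coarse Baum--Connes conjecture \cite{Yu00}. For a countable group it is the same as exactness of the reduced $C^*$-algebra \cite{GK02,HR00,Oza00}. It also controls the structure of Roe algebras. Under Property~A, the Roe algebra equals the quasi-local algebra \cite{SZ20} and the maximal Roe algebra \cite{SW13}. Fu, Li and Zhang recently proved that each of these equalities implies Property~A \cite{FLZ}; see also Deng and Tian \cite{DT} for the second one. Both comparisons are thereby reduced to deciding whether a given space has Property~A.

For one of the basic classes of spaces in higher index theory, the universal covers of closed nonpositively curved manifolds, this has remained undecided. More generally, it is a well-known problem whether all $\CAT$ groups are exact. The coarse Baum--Connes conjecture for these spaces is proved by a homotopy argument which gives no information about Property~A \cite{HR95,FO20}. Positive answers are known when there is additional structure: for linear groups \cite{GHW05}, finite-dimensional $\CAT$ cube complexes \cite{BCGNW,Wri12}, buildings \cite{Cam09,Lec10}, coarse median spaces of finite rank and at most exponential growth \cite{SW17}, and two-dimensional systolic complexes \cite{HO18}. To our knowledge, even coarse embeddability into Hilbert space was open for general $\CAT$ groups.

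In this paper, we solve the problem, using no structure beyond convexity of the metric.

We write $B(x,R)$ for a closed ball in a metric space $(X,d)$, and $\Prob(X)$ for the set of finitely supported probability measures on $X$. The space $X$ has \emph{Property~A} if for any $r,\varepsilon>0$ there are $s>0$ and measures $\mu_x\in\Prob(X)$, with $\mu_x$ supported in $B(x,s)$, such that $\|\mu_x-\mu_y\|_1<\varepsilon$ whenever $d(x,y)\le r$. A space $Z$ has \emph{bounded geometry} if $\sup_{z\in Z}|B(z,R)|<\infty$ for every $R$. For such spaces the definition above is equivalent to Yu's \cite{HR00}. We say that $X$ has \emph{coarse bounded geometry} if it lies within bounded distance of a subspace of bounded geometry. This holds whenever $X$ is proper and admits a proper cocompact isometric action of a discrete group.

\subsection{CAT(0) spaces and convex midpoints}

Our main result is the following.

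\begin{introthm}\label{introthm:cat0}
Every $\CAT$ space of coarse bounded geometry has Property~A.
\end{introthm}

Recall that a \emph{$\CAT$ group} is a discrete group acting properly and cocompactly by isometries on a proper $\CAT$ space.

\begin{introcor}\label{introcor:cat0}
Every $\CAT$ group is exact. So is the fundamental group of every complete Riemannian manifold whose sectional curvature is nonpositive and bounded below.
\end{introcor}

Theorem~\ref{introthm:cat0} is a special case of a statement about a much weaker curvature condition. We say that $X$ has \emph{coarse convex midpoints} if there is $\delta\ge0$ such that for any $b,x\in X$ there is $m\in X$ with
\begin{equation}\label{eq:midpoint}
 d(m,y)\le\tfrac12d(b,y)+\tfrac12d(x,y)+\delta\quad\text{for all }y\in X.
\end{equation}
This is a coarse version of Takahashi's convexity \cite{Tak70}. The point $m$ need not be unique, and need not depend continuously on $b$ and $x$.

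\begin{introthm}\label{introthm:midpoints}
Every metric space with coarse convex midpoints and coarse bounded geometry has Property~A.
\end{introthm}

Condition \eqref{eq:midpoint} holds in Busemann spaces, in Helly graphs \cite{CCGHO}, in systolic complexes \cite{JS06}, and in the bolic spaces of Kasparov and Skandalis \cite{KS03}. This gives the following.

\begin{introcor}\label{introcor:groups}
A countable group acting properly by isometries on a space as in Theorem~\ref{introthm:midpoints} is exact. In particular, all Helly groups and all systolic groups are exact.
\end{introcor}

By work of Huang and Osajda \cite{HuO21}, Helly groups include the weak Garside groups of finite type.

Returning to Roe algebras, let $Y$ be a discrete space of bounded geometry and $\H_0$ a separable Hilbert space. Following \cite{FLZ}, denote the Roe algebra, the quasi-local algebra and the maximal Roe algebra of $Y$ by $C^*(Y;\H_0)$, $C^*_q(Y;\H_0)$ and $C^*_{\max}(Y;\H_0)$.

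\begin{introcor}\label{introcor:roe}
Suppose that $Y$ coarsely embeds into a space as in Theorem~\ref{introthm:midpoints}. Then $C^*(Y;\H_0)=C_q^*(Y;\H_0)$, and the canonical map $C^*_{\max}(Y;\H_0)\to C^*(Y;\H_0)$ is an isomorphism.
\end{introcor}

\subsection{Compression and dimension growth}

The proof of Theorem~\ref{introthm:midpoints} gives polynomial estimates. They yield two conclusions which do not follow from Property~A alone.

\begin{introthm}\label{introthm:quantitative}
Let $X$ have coarse convex midpoints and coarse bounded geometry. There is a constant $C$ for which the following hold.
\begin{enumerate}
\item There is a $C$-Lipschitz map $f$ from $X$ to a Hilbert space such that
\[
 \|f(x)-f(y)\|\ge\frac{\sqrt{d(x,y)}}{2\log_2d(x,y)}\quad\text{whenever}\quad d(x,y)\ge C.
\]
\item For every $R\ge1$, there is a cover of $X$ by sets of diameter at most $CR^3$ such that each ball of radius $R$ meets at most $CR^3$ of them.
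\end{enumerate}
\end{introthm}

Thus $\CAT$ groups, Helly groups and systolic groups have Hilbert compression at least $1/2$ in the sense of \cite{GK04}, and polynomial dimension growth in the sense of \cite{Dra06}. Finite asymptotic dimension would require a bound independent of $R$ on the number of sets met by a ball in (2). We do not prove this.

\subsection{Complexes which are not locally finite}

Many groups act naturally on nonpositively curved complexes with infinite stabilisers. By a \emph{$\CAT$ complex with finitely many shapes} we mean a piecewise Euclidean or piecewise hyperbolic simplicial complex, with finitely many isometry types of simplices, whose intrinsic metric is $\CAT$. Polyhedral complexes are covered by barycentric subdivision (see \cite[Chapter~I.7]{BH}).

\begin{introthm}\label{introthm:complex}
Let $X$ be a $\CAT$ complex with finitely many shapes, not necessarily locally finite. Then:
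\begin{enumerate}
\item $X$ has Property~A.
\item Suppose that $X$ has countably many vertices and that a countable group $G$ acts on $X$ by simplicial isometries. Then $G$ is exact \emph{if and only if} all vertex stabilisers are exact.
\end{enumerate}
\end{introthm}

Permanence results of this kind were known for cube complexes \cite{GN11}, for buildings \cite{Lec10}, and for certain two-dimensional negatively curved complexes \cite{HH20}. In the last of these papers, Horbez and Huang deduce exactness of two-dimensional Artin groups of hyperbolic type. Theorem~\ref{introthm:complex} removes the hyperbolicity assumption.

\begin{introcor}\label{introcor:artin}
An Artin group is exact whenever its Deligne complex is $\CAT$ for the Moussong metric. In particular, every two-dimensional Artin group is exact.
\end{introcor}

\subsection{Outline of proofs}

Fix a base point $o$. To construct $\mu_x$, we run a random path from $o$ towards $x$ and stop it at distance about $S$ from $x$. At each step the path takes fresh aim at $x$ from its current position. Convexity ensures that any step which roughly points at $x$ makes definite progress. This is formalised in Section~\ref{sec:prep} by the notion of a descent.

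Seen from distance $k$, two neighbouring targets $x$ and $y$ lie in directions differing by $O(1/k)$. So the two laws for the next step differ by $O(1/k)$ in total variation. These errors are not summable. In Section~\ref{sec:descent} we use instead that, in the Hellinger metric, it is their \emph{squares} that add up. The total error is then governed by $\sum_{k\ge S}k^{-2}$, which is small however far $x$ is from $o$. Theorems~\ref{introthm:cat0} and~\ref{introthm:midpoints} follow in Section~\ref{sec:bounded}.

Two ingredients of this argument have well-known precedents. Recursively averaged paths towards a target were used by Mineyev in hyperbolic groups \cite{Min01}, where nearby paths converge exponentially fast. No such convergence is available or needed here. The square-summability principle goes back to Kakutani's theorem on product measures \cite{Kak48}. Its adaptive form underlies the composition theorem for differential privacy \cite{DRV10} and the analysis of noisy gradient descent \cite{BST14}.

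In Section~\ref{sec:quantitative} we prove a higher-moment version of the main estimate, and combine it with the Lov\'asz local lemma to obtain Theorem~\ref{introthm:quantitative}. Section~\ref{sec:complex} proves Theorem~\ref{introthm:complex}. There, mass can escape inside a ball which is not compact, and we recover it by taking asymptotic centres.

\section{Preparations: measures and descents}\label{sec:prep}

\subsection{Elementary facts about measures}

Recall that a map $f:Y\to X$ is a \emph{coarse embedding} if $d(f(y),f(y'))$ is bounded above and below by functions of $d(y,y')$ which tend to infinity.

\begin{lem}\label{lem:pullback}
If $X$ has Property~A and $f:Y\to X$ is a coarse embedding, then $Y$ has Property~A.
\end{lem}

\begin{proof}
Choose $\kappa:X\to Y$ with $d(f(\kappa(u)),u)\le d(u,f(Y))+1$ for all $u\in X$. Given measures $\mu_x$ supported in $B(x,s)$, put $\nu_y:=\kappa_*\mu_{f(y)}$. If $u\in B(f(y),s)$, then $d(f(\kappa(u)),f(y))\le2s+1$. Hence $\nu_y$ is supported in a ball about $y$ whose radius depends only on $s$ and $f$. Moreover, $\|\nu_y-\nu_{y'}\|_1\le\|\mu_{f(y)}-\mu_{f(y')}\|_1$.
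\end{proof}

For $\mu,\nu\in\Prob(X)$, the \emph{Hellinger affinity} is $\alpha(\mu,\nu):=\sum_z\sqrt{\mu(z)\nu(z)}$. It lies in $[0,1]$, and
\begin{equation}\label{eq:hellinger}
 \|\sqrt\mu-\sqrt\nu\|_2^2=2-2\alpha(\mu,\nu),\qquad
 \|\mu-\nu\|_1\le2\|\sqrt\mu-\sqrt\nu\|_2 .
\end{equation}
When $q>1$ and $\supp\,\mu\subseteq\supp\,\nu$, we also put
\[
 \Phi_q(\mu,\nu):=\sum_{z\in\supp\,\nu}\mu(z)^q\nu(z)^{1-q}.
\]

\begin{lem}\label{lem:mixture}
Let $\mu=\sum_ia_i\mu_i$ and $\nu=\sum_ic_i\nu_i$ be finite convex combinations of elements of $\Prob(X)$. Then:
\begin{enumerate}
\item $\alpha(\mu,\nu)\ge\sum_i\sqrt{a_ic_i}\,\alpha(\mu_i,\nu_i)$.
\item If $c_i>0$ and $\supp\,\mu_i\subseteq\supp\,\nu_i$ for all $i$, then $\supp\,\mu\subseteq\supp\,\nu$ and $\Phi_q(\mu,\nu)\le\sum_ia_i^qc_i^{1-q}\Phi_q(\mu_i,\nu_i)$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix $z$, and put $s_i=a_i\mu_i(z)$ and $t_i=c_i\nu_i(z)$. The Cauchy--Schwarz inequality gives $\sum_i\sqrt{s_it_i}\le(\sum_is_i)^{1/2}(\sum_it_i)^{1/2}$. In case (2), H\"older's inequality gives
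\[
 \Big(\sum_is_i\Big)^q\le\Big(\sum_{i:\,t_i>0}s_i^qt_i^{1-q}\Big)\Big(\sum_it_i\Big)^{q-1}.
\]
Both statements follow by summing over $z$.
\end{proof}

\subsection{Descents}

The following definition contains all the geometry that we use. One should think of $\sigma(b,y)$ as the next position of a traveller at $b$ who is heading for $y$.

\begin{defn}\label{defn:descent}
Let $0<\theta\le1$ and $N,d_0\ge1$. A \emph{descent} on $X$ with constants $(\theta,N,d_0)$ is a map $\sigma:X\times X\to X$ such that, whenever $D:=d(b,x)\ge d_0$, the set
\[
 \Sigma(b,x):=\{\sigma(b,y):y\in B(x,\theta D)\}
\]
has at most $N$ elements and is contained in $B(x,D-1)$.
\end{defn}

So the targets close to $x$ produce boundedly many steps, and each of these steps makes progress towards $x$ itself.

\begin{prop}\label{prop:descent}
Suppose that $X$ has coarse convex midpoints, and let $Z\subseteq X$ be a subspace of bounded geometry such that every point of $X$ is within distance $c$ of a point of $Z$. Then $X$ admits a descent with values in $Z$. Its constant $N$ can be chosen so that
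\begin{equation}\label{eq:growth}
 |Z\cap B(z,n)|\le N^n\quad\text{for all }z\in Z\text{ and all integers }n\ge0.
\end{equation}
\end{prop}

\begin{proof}
Let $m(b,x)$ denote a choice of point satisfying \eqref{eq:midpoint}. Define $m_0(b,y):=y$ and $m_{k+1}(b,y):=m(b,m_k(b,y))$. Induction on $k$ gives
\begin{equation}\label{eq:iterated}
 d(m_k(b,y),x)\le(1-2^{-k})\,d(b,x)+2^{-k}d(y,x)+2\delta\quad\text{for all }x\in X.
\end{equation}
Put
\[
 r:=2(1+2\delta+c),\quad d_0:=2r,\quad\theta:=\tfrac14,\quad N:=\sup_{z\in Z}|Z\cap B(z,6r)|.
\]
If $d(b,y)\ge r$, let $k\ge0$ be the integer with $r\le2^{-k}d(b,y)<2r$, and let $\sigma(b,y)$ be a point of $Z$ within distance $c$ of $m_k(b,y)$. Taking $x=b$ in \eqref{eq:iterated}, we see that
\begin{equation}\label{eq:short-step}
 d(\sigma(b,y),b)\le2r+2\delta+c\le3r.
\end{equation}
If $d(b,y)<r$, let $\sigma(b,y)$ be any point of $Z$.

Suppose that $D=d(b,x)\ge d_0$ and $y\in B(x,D/4)$. Then $r\le d(b,y)\le5D/4$. By \eqref{eq:short-step}, $\Sigma(b,x)$ lies in $Z\cap B(b,3r)$, and so has at most $N$ elements. The number $t=2^{-k}$ used to define $\sigma(b,y)$ satisfies $t\ge4r/(5D)$. Hence \eqref{eq:iterated} gives
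\[
 d(\sigma(b,y),x)\le D-\tfrac34tD+2\delta+c\le D-\tfrac35r+2\delta+c\le D-1.
\]
Thus $\sigma$ is a descent.

For \eqref{eq:growth}, let $n\ge1$ and $b\in Z\cap B(z,n)$. If $d(b,z)<d_0$, then $b$ is within $3r$ of $z$. Otherwise $b$ is within $3r$ of $\sigma(b,z)$, which belongs to $Z\cap B(z,n-1)$. Therefore $|Z\cap B(z,n)|\le N|Z\cap B(z,n-1)|$, and \eqref{eq:growth} follows.
\end{proof}

\section{Random descent and the Hellinger estimate}\label{sec:descent}

In this section we prove the estimate on which all our results rest. No assumption of bounded geometry is made.

\begin{prop}\label{prop:main}
Let $X$ be a metric space with a descent with constants $(\theta,N,d_0)$, and put $L:=12\sqrt{2N+1}/\theta$. For each integer $S\ge d_0$ there are measures $\mu_x\in\Prob(X)$, with $\mu_x$ supported in $B(x,2S)$, such that
\begin{equation}\label{eq:main}
 \|\sqrt{\mu_x}-\sqrt{\mu_y}\|_2\le L\sqrt{3/S}\;d(x,y)\quad\text{for all }x,y\in X.
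\end{equation}
In particular, $X$ has Property~A.
\end{prop}

Fix the descent $\sigma$ and the integer $S$. We first define the law of a single step. Let $\dagger$ be a symbol not in $X$, which stands for the instruction to stop. For $b,p\in X$, put $A(b,p):=\{y\in X:\sigma(b,y)=p\}$. For $b,x\in X$, define a function $w_{b,x}$ on $X\sqcup\{\dagger\}$ by
\begin{equation}\label{eq:weights}
\begin{aligned}
 w_{b,x}(\dagger)&:=\big(2S-d(b,x)\big)_+,\\
 w_{b,x}(p)&:=\big(\theta(d(b,x)-S)-d(x,A(b,p))\big)_+\quad\text{for }p\in X.
\end{aligned}
\end{equation}
Here $t_+=\max\{t,0\}$, and the distance to the empty set is $+\infty$.

\begin{lem}\label{lem:weights}
Let $b,x,y\in X$ and $D:=d(b,x)$. Then:
\begin{enumerate}
\item If $p\in X$ and $w_{b,x}(p)>0$, then $D>S$ and $p\in\Sigma(b,x)$. In particular, there are at most $N$ such points, and each satisfies $d(p,x)\le D-1$.
\item $\|w_{b,x}\|_2\ge\frac\theta3\max\{S,D\}$.
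\item The unit vectors $v_{b,x}:=w_{b,x}/\|w_{b,x}\|_2$ satisfy
\[
 \|v_{b,x}-v_{b,y}\|_2\le\frac{L\,d(x,y)}{\max\{S,D\}}.
\]
\end{enumerate}
\end{lem}

\begin{proof}
(1). If $w_{b,x}(p)>0$, then $D>S\ge d_0$ and $A(b,p)$ meets $B(x,\theta D)$. Now apply Definition~\ref{defn:descent}.

(2). If $D\le3S/2$, then $w_{b,x}(\dagger)\ge S/2\ge\frac13\max\{S,D\}$. If $D>3S/2$, take $p=\sigma(b,x)$. Then $x\in A(b,p)$, so $w_{b,x}(p)=\theta(D-S)\ge\theta D/3$.

(3). Each coordinate in \eqref{eq:weights} is a $2$-Lipschitz function of $x$. By (1), the vector $w_{b,x}-w_{b,y}$ has at most $2N+1$ nonzero coordinates. Hence
\[
 \|w_{b,x}-w_{b,y}\|_2\le2\sqrt{2N+1}\,d(x,y).
\]
Any two nonzero vectors $w,w'$ in a normed space satisfy
\begin{equation}\label{eq:normalise}
 \Big\|\frac{w}{\|w\|}-\frac{w'}{\|w'\|}\Big\|\le\frac{2\|w-w'\|}{\|w\|}.
\end{equation}
Together with (2), this gives the estimate.
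\end{proof}

Consider the Markov chain which, when at $b$, stops with probability $v_{b,x}(\dagger)^2$ and moves to $p$ with probability $v_{b,x}(p)^2$. Let $\mu_x^b$ be the law of the point where it stops, when started at $b$. Formally, we define
\begin{equation}\label{eq:recursion}
 \mu_x^b:=v_{b,x}(\dagger)^2\,\delta_b+\sum_{p\in X}v_{b,x}(p)^2\,\mu_x^p,
\end{equation}
where $\delta_b$ is the point mass at $b$. By Lemma~\ref{lem:weights}(1), the sum has at most $N$ nonzero terms, and each of them has $\lfloor d(p,x)\rfloor<\lfloor d(b,x)\rfloor$. So \eqref{eq:recursion} defines $\mu_x^b\in\Prob(X)$ by induction on $\lfloor d(b,x)\rfloor$. Since $v_{b,x}(\dagger)=0$ when $d(b,x)\ge2S$, the measure $\mu_x^b$ is supported in $B(x,2S)$.

We will twice use the inequality
\begin{equation}\label{eq:sum}
 \sum_{k=0}^\infty\frac1{\max\{S,k\}^2}\le\frac{S+1}{S^2}+\frac1S\le\frac3S.
\end{equation}

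\begin{proof}[Proof of Proposition~\ref{prop:main}]
Fix $x,y\in X$, and put $\beta(b):=1-\alpha(\mu_x^b,\mu_y^b)\ge0$. We claim that
\begin{equation}\label{eq:induction}
 \beta(b)\le\frac{L^2d(x,y)^2}{2}\sum_{k=0}^{n}\frac1{\max\{S,k\}^2},\quad\text{where }n=\lfloor d(b,x)\rfloor.
\end{equation}
Applying Lemma~\ref{lem:mixture}(1) to \eqref{eq:recursion} for $x$ and for $y$, we obtain
\[
 1-\beta(b)\ge v_{b,x}(\dagger)v_{b,y}(\dagger)+\sum_{p\in X}v_{b,x}(p)v_{b,y}(p)\big(1-\beta(p)\big).
\]
Since $1-\langle v_{b,x},v_{b,y}\rangle=\frac12\|v_{b,x}-v_{b,y}\|_2^2$, this can be rewritten as
\begin{equation}\label{eq:one-step}
 \beta(b)\le\tfrac12\|v_{b,x}-v_{b,y}\|_2^2+\sum_{p\in X}v_{b,x}(p)v_{b,y}(p)\,\beta(p).
\end{equation}
By Lemma~\ref{lem:weights}(3), the first term on the right is at most the term $k=n$ on the right of \eqref{eq:induction}. The coefficients $v_{b,x}(p)v_{b,y}(p)$ are non-negative and have sum at most one. They vanish unless $\lfloor d(p,x)\rfloor\le n-1$, and in particular they all vanish when $n=0$. Hence \eqref{eq:induction} follows from \eqref{eq:one-step} by induction on $n$.

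Now fix $o\in X$ and set $\mu_x:=\mu_x^o$ for all $x$. By \eqref{eq:hellinger}, \eqref{eq:induction} and \eqref{eq:sum},
\[
 \|\sqrt{\mu_x}-\sqrt{\mu_y}\|_2^2=2\beta(o)\le\frac{3L^2d(x,y)^2}{S}.
\]
This is \eqref{eq:main}. By \eqref{eq:hellinger} again,
\begin{equation}\label{eq:l1}
 \|\mu_x-\mu_y\|_1\le2L\sqrt{3/S}\;d(x,y).
\end{equation}
Since $S$ can be taken arbitrarily large, $X$ has Property~A.
\end{proof}

\section{Spaces of coarse bounded geometry}\label{sec:bounded}

\subsection{Examples of convex midpoints}

We check \eqref{eq:midpoint} for the classes mentioned in the introduction. Graphs and systolic complexes are identified with their vertex sets, equipped with the edge-path metric.

\begin{lem}\label{lem:examples}
The following spaces have coarse convex midpoints:
\begin{enumerate}
\item $\CAT$ spaces and, more generally, Busemann spaces;
\item Helly graphs and injective metric spaces;
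\item systolic complexes;
\item bolic spaces.
\end{enumerate}
\end{lem}

\begin{proof}
(1). In these spaces each function $d(\cdot,y)$ is convex along geodesics. This is part of the definition of a Busemann space, and is \cite[Proposition~II.2.2]{BH} in the $\CAT$ case. Take $m$ to be the midpoint of $[b,x]$, and $\delta=0$.

(2). The defining property is that balls $B(y_i,r_i)$ have a common point whenever $r_i+r_j\ge d(y_i,y_j)$ for all $i,j$, the radii being integers in the case of graphs. The radii $r_y:=\frac12(d(b,y)+d(x,y))$, for $y\in X$, satisfy this condition by the triangle inequality. Round them up in the case of graphs, and let $m$ be a common point of the balls. Then \eqref{eq:midpoint} holds with $\delta=1/2$.

(3). Osajda and Przytycki \cite[Section~3]{OP09} prove that any two vertices are joined by a \emph{good geodesic}, and that there is a universal constant $D_0$ with the following property. If $(x_0,\dots,x_n)$ and $(y_0,\dots,y_l)$ are good geodesics with $x_0=y_0$, then
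\[
 d(x_{\lfloor tn\rfloor},y_{\lfloor tl\rfloor})\le t\,d(x_n,y_l)+D_0\quad\text{for }0\le t\le1.
\]
Choose a good geodesic from $b$ to $x$ and put $m:=x_{\lfloor n/2\rfloor}$. Comparing with a good geodesic from $b$ to $y$ gives $d(m,y)\le\frac12d(x,y)+D_0+\lceil d(b,y)/2\rceil$. So we may take $\delta=D_0+1/2$.

(4). One of the axioms of a bolic space \cite[Section~2]{KS03} provides $\delta'\ge0$ and, for all $b$ and $x$, a point $m$ such that
\[
 2d(m,y)\le\big(2d(b,y)^2+2d(x,y)^2-d(b,x)^2\big)^{1/2}+4\delta'\quad\text{for all }y.
\]
Since $d(b,x)\ge|d(b,y)-d(x,y)|$, the square root is at most $d(b,y)+d(x,y)$. So we may take $\delta=2\delta'$.
\end{proof}

\subsection{Proof of Theorems~\ref{introthm:cat0} and~\ref{introthm:midpoints}}

A space with coarse convex midpoints and coarse bounded geometry has a descent by Proposition~\ref{prop:descent}. It therefore has Property~A by Proposition~\ref{prop:main}. This proves Theorem~\ref{introthm:midpoints}. Theorem~\ref{introthm:cat0} follows by Lemma~\ref{lem:examples}(1). \qed

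\begin{rem}
The assumption of coarse bounded geometry cannot be dropped. Infinite-dimensional Hilbert space is $\CAT$, and it coarsely contains a space of bounded geometry without Property~A \cite{AGS}.
\end{rem}

\subsection{Applications to groups and Roe algebras}

We equip each countable group with a proper left-invariant metric.

\begin{proof}[Proof of Corollaries~\ref{introcor:cat0} and~\ref{introcor:groups}]
If $G$ acts properly by isometries on $X$, in the sense that $\{g:d(o,go)\le R\}$ is finite for every $R$, then the orbit map $g\mapsto go$ is a coarse embedding. When $X$ is as in Theorem~\ref{introthm:midpoints}, Lemma~\ref{lem:pullback} shows that $G$ has Property~A. Hence $G$ is exact (see \cite[Chapter~5]{BO}).

By definition, $\CAT$ groups, Helly groups and systolic groups act properly and cocompactly on proper spaces listed in Lemma~\ref{lem:examples}. An orbit of such an action has bounded geometry, and the whole space lies within bounded distance of it. So these groups are exact.

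Finally, let $M$ be a complete manifold whose sectional curvature is nonpositive and bounded below. Its universal cover is $\CAT$. By the Bishop--Gromov inequality, a maximal $1$-separated subset of the universal cover has bounded geometry. Since $\pi_1(M)$ acts properly on the universal cover, it is exact.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{introcor:roe}]
By Theorem~\ref{introthm:midpoints} and Lemma~\ref{lem:pullback}, $Y$ has Property~A. The two conclusions follow from \cite[Theorem~3.3]{SZ20} and \cite[Proposition~1.3]{SW13}, respectively; see also \cite[Theorems~A and~E]{FLZ}.
\end{proof}

\section{Compression and dimension growth}\label{sec:quantitative}

Here we prove Theorem~\ref{introthm:quantitative}. Its first part follows directly from \eqref{eq:main}. For the second part we must compare all the measures $\mu_y$, for $y$ in a ball, at the same time. A ball may contain exponentially many points, so we need higher moments.

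\subsection{A higher-moment estimate}

We keep the notation of Section~\ref{sec:descent}.

\begin{prop}\label{prop:envelope}
Let $R\ge1$ be an integer, put $S:=\lceil288L^2+d_0\rceil R^3$, and let $\mu_y=\mu_y^o$ be the measures defined by \eqref{eq:recursion}. Then for each $x\in X$ and each non-empty finite set $F\subseteq B(x,R)$,
\[
 \sum_{z\in X}\max_{y\in F}\mu_y(z)\le e\,|F|^{1/(2R)}.
\]
\end{prop}

\begin{proof}
Put $q:=2R\ge2$. The choice of $S$ ensures that
\begin{equation}\label{eq:S-large}
 S-R\ge d_0,\qquad\theta(S-R)\ge R,\qquad qLR/S\le\tfrac12.
\end{equation}

We first construct a reference chain. For $b\in X$, let $\bar w_b$ be the pointwise supremum of the functions $w_{b,y}$ over $y\in B(x,R)$, and write $D=d(b,x)$. Suppose that $\bar w_b(p)>0$ for some $p\in X$. Then some $y\in B(x,R)$ satisfies $d(y,A(b,p))<\theta(D+R-S)$. By \eqref{eq:S-large}, it follows that $D>d_0$ and
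\[
 d(x,A(b,p))<\theta(D+R-S)+R\le\theta D.
\]
Hence $p\in\Sigma(b,x)$. So there are at most $N$ such points $p$, and they all lie in $B(x,D-1)$. Put $\bar v_b:=\bar w_b/\|\bar w_b\|_2$. As in \eqref{eq:recursion}, we may define
\[
 \nu^b:=\bar v_b(\dagger)^2\,\delta_b+\sum_{p\in X}\bar v_b(p)^2\,\nu^p
\]
by induction on $\lfloor d(b,x)\rfloor$.

Next, fix $y\in B(x,R)$ and compare single steps. Put $\eta:=LR/\max\{S,D\}$, so that $q\eta\le1/2$ and $\eta\le1/4$. The vector $\bar w_b-w_{b,y}$ has at most $N+1$ nonzero coordinates, each in $[0,4R]$. Since $\bar w_b\ge w_{b,x}$, Lemma~\ref{lem:weights}(2) gives $\|\bar w_b-w_{b,y}\|_2\le\eta\|\bar w_b\|_2$. Using \eqref{eq:normalise}, we obtain
\[
 \|v_{b,y}-\bar v_b\|_2\le2\eta\quad\text{and}\quad0\le v_{b,y}\le(1-\eta)^{-1}\bar v_b.
\]
On the support of $\bar v_b$, let $\rho:=(v_{b,y}/\bar v_b)^2$. Then $\sum\bar v_b^2\rho=1$. By Bernoulli's inequality, $\rho^q\le(1-\eta)^{-2q}\le(1-q\eta)^{-2}\le4$. Since $(\sqrt\rho+1)^2\le(7/3)^2<6$, we also have
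\[
 \sum\bar v_b^2(\rho-1)^2\le6\|v_{b,y}-\bar v_b\|_2^2\le24\eta^2.
\]
Taylor's formula gives $\rho^q\le1+q(\rho-1)+2q^2(\rho-1)^2$. Therefore
\begin{equation}\label{eq:moment-step}
 \sum\bar v_b^2\rho^q\le1+48q^2\eta^2\le\exp\Big(\frac{48q^2L^2R^2}{\max\{S,D\}^2}\Big).
\end{equation}

By Lemma~\ref{lem:mixture}(2) and induction, $\supp\,\mu_y^b\subseteq\supp\,\nu^b$ and
\[
 \Phi_q(\mu_y^b,\nu^b)\le\bar v_b(\dagger)^2\rho(\dagger)^q+\sum_{p\in X}\bar v_b(p)^2\rho(p)^q\,\Phi_q(\mu_y^p,\nu^p),
\]
where terms outside the support of $\bar v_b$ are omitted. Using \eqref{eq:moment-step}, induction on $\lfloor d(b,x)\rfloor$ shows that
\[
 \Phi_q(\mu_y^b,\nu^b)\le\exp\Big(48q^2L^2R^2\sum_{k=0}^{\lfloor d(b,x)\rfloor}\frac1{\max\{S,k\}^2}\Big).
\]
By \eqref{eq:sum}, the right-hand side is at most $\exp(144q^2L^2R^2/S)\le e^q$.

Finally, put $\nu:=\nu^o$, which does not depend on $y$. Jensen's inequality gives
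\[
 \sum_z\max_{y\in F}\mu_y(z)
 \le\Big(\sum_{z\in\supp\,\nu}\nu(z)\max_{y\in F}\frac{\mu_y(z)^q}{\nu(z)^q}\Big)^{1/q}
 \le\Big(\sum_{y\in F}\Phi_q(\mu_y,\nu)\Big)^{1/q}\le e|F|^{1/q}.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{introthm:quantitative}}

Let $Z$, $c$ and the descent be as in Proposition~\ref{prop:descent}, and fix $o\in Z$.

(1). Choose $k_0\ge1$ with $2^{k_0}\ge d_0$. For $k\ge k_0$, let $\xi_x^k:=\sqrt{\mu_x}\in\ell^2(X)$, where $\mu_x$ is given by Proposition~\ref{prop:main} with $S=2^k$. Define
\[
 f(x):=\bigoplus_{k\ge k_0}\frac{2^{k/2}}{k}\,(\xi_x^k-\xi_o^k).
\]
By \eqref{eq:main}, $f$ is well defined and $\|f(x)-f(y)\|^2\le3L^2d(x,y)^2\sum_kk^{-2}$. Suppose that $2^{k+2}<d(x,y)\le2^{k+3}$ with $k\ge k_0$. Then $\xi_x^k$ and $\xi_y^k$ are unit vectors with disjoint supports, so
\[
 \|f(x)-f(y)\|\ge\frac{\sqrt2\cdot2^{k/2}}{k}\ge\frac{\sqrt{d(x,y)}}{2\log_2d(x,y)}.
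\]

(2). It suffices to construct the covers on $Z$, for integers $R\ge1$. Indeed, we can then pull them back along a map $X\to Z$ which moves points by at most $c$, and enlarge the constant $C$. Take $S$ and $\mu_y$ as in Proposition~\ref{prop:envelope}.

For $z\in X$ and $t>0$, the set $U_{z,t}:=\{y\in Z:\mu_y(z)>t\}$ has diameter at most $4S$. Let $\U$ be the collection of non-empty sets of this form. Since $Z$ has bounded geometry, each ball meets only finitely many members of $\U$. For $U\in\U$, let $\lambda(U)$ be the sum over $z$ of the Lebesgue measures of the sets $\{t>0:U_{z,t}=U\}$. For each $x\in Z$, we have
\[
 \sum_{U\ni x}\lambda(U)=\sum_z\mu_x(z)=1.
\]
Proposition~\ref{prop:envelope} and \eqref{eq:growth} give
\[
 \sum_{U:\,U\cap B(x,R)\ne\emptyset}\lambda(U)=\sum_z\max_{y\in Z\cap B(x,R)}\mu_y(z)\le\Lambda:=e\sqrt N.
\]

Put $K:=6S\log N+2$, and select each $U\in\U$ independently with probability $1-e^{-K\lambda(U)}$. A given point $x\in Z$ lies in no selected set with probability $e^{-K}$. Let $T_x$ be the number of selected sets meeting $B(x,R)$. Each $U$ is selected with probability at most $K\lambda(U)$, so $\mathbb E\,e^{T_x}\le e^{(e-1)K\Lambda}$. By Markov's inequality,
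\[
 \mathbb P(T_x>3K\Lambda)\le e^{(e-4)K\Lambda}\le e^{-K}.
\]
Let $E_x$ be the event that $x$ is uncovered or $T_x>3K\Lambda$. It has probability at most $2e^{-K}$, and it is determined by the sets meeting $B(x,R)$. As $4S+2R\le6S$, it is independent of the family of all $E_{x'}$ with $d(x,x')>6S$. By \eqref{eq:growth}, at most $N^{6S}$ points $x'\in Z$, including $x$, satisfy $d(x,x')\le6S$. Since
\[
 e\cdot2e^{-K}\cdot N^{6S}=2/e<1,
\]
the symmetric Lov\'asz local lemma \cite[Corollary~5.1.2]{AS} shows that any finitely many of the events $E_x$ can be avoided simultaneously. Each $E_x$ is a clopen subset of the compact space $\{0,1\}^{\U}$, so some selection avoids them all. The selected sets cover $Z$, they have diameter at most $4S$, and each ball $B(x,R)$ with $x\in Z$ meets at most $3K\Lambda$ of them. Both bounds are at most a constant multiple of $R^3$. \qed

\section{Complexes with finitely many shapes}\label{sec:complex}

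Throughout this section, $X$ is a $\CAT$ complex with finitely many shapes, with vertex set $V$ and dimension $n$. It is a complete geodesic space \cite[Theorem~I.7.19]{BH}.

Let $\lambda_v:X\to[0,1]$, for $v\in V$, be the barycentric coordinates. On a hyperbolic simplex they are defined by radial projection in the hyperboloid model. They are preserved by simplicial isometries. Since there are finitely many shapes, there is $\ell\ge1$ such that every $\lambda_v$ is $\ell$-Lipschitz on every simplex. As the metric is intrinsic, every $\lambda_v$ is then $\ell$-Lipschitz on $X$.

\subsection{A descent without local finiteness}

Finite dimension now takes over the role of bounded geometry.

\begin{prop}\label{prop:complex-descent}
The complex $X$ admits a descent.
\end{prop}

\begin{proof}
Let $c$ bound the diameters of the simplices. For $u\in X$, choose a vertex $\pi(u)$ with $\lambda_{\pi(u)}(u)\ge1/(n+1)$. Then $d(u,\pi(u))\le c$. Put $\Delta:=1/(2\ell(n+1))\le1$. If $d(u,u')\le\Delta$, then $\lambda_{\pi(u')}(u)>0$. At most $n+1$ coordinates are nonzero at $u$, so
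\begin{equation}\label{eq:multiplicity}
 |\pi(B(u,\Delta))|\le n+1\quad\text{for all }u\in X.
\end{equation}

Put $r:=c+2$, $d_0:=2r$ and $\theta:=\Delta/(2r)$. Let $\gamma_{b,y}$ be the unit speed geodesic from $b$ to $y$. Define $\sigma(b,y):=\pi(\gamma_{b,y}(r))$ if $d(b,y)\ge r$, and $\sigma(b,y):=b$ otherwise.

Suppose that $D=d(b,x)\ge d_0$ and $d(x,y)\le\theta D$. Then $d(b,y)\ge r$. Put $t:=r/D$. By convexity of the metric \cite[Proposition~II.2.2]{BH}, the point $\gamma_{b,y}(t\,d(b,y))$ is within $t\,d(x,y)$ of $\gamma_{b,x}(r)$. Its distance to $\gamma_{b,y}(r)$ is $t|d(b,y)-D|\le t\,d(x,y)$. Hence
\[
 d(\gamma_{b,x}(r),\gamma_{b,y}(r))\le2t\theta D=\Delta.
\]
By \eqref{eq:multiplicity}, $\Sigma(b,x)$ has at most $n+1$ elements. Moreover,
\[
 d(\sigma(b,y),x)\le c+\Delta+(D-r)\le D-1.\qedhere
\]
\end{proof}

\subsection{Asymptotic centres}

Assume from now on that $V$ is countable, so that $X$ is separable, and that a countable group $G$ acts on $X$ by simplicial isometries. Fix $o\in X$.

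Give the space of $1$-Lipschitz functions $X\to\RR$ the topology of pointwise convergence. The group $G$ acts on it by homeomorphisms, via $(gf)(x)=f(g^{-1}x)$. The map $z\mapsto d(z,\cdot)$ is equivariant, and we use it to regard $X$ as a subset of this space. Let $K_R$ be the closure of $B(o,R)$, and put $K_\infty:=\bigcup_RK_R$. Each $K_R$ is compact and metrisable, and $gK_R\subseteq K_{R+d(o,go)}$.

The next lemma is the standard construction of the asymptotic centre. We include the proof in order to check measurability.

\begin{lem}\label{lem:centre}
Each $f\in K_\infty$ attains its minimum at a unique point $\cen(f)\in X$. The map $\cen:K_\infty\to X$ is equivariant, and is Borel on each $K_R$.
\end{lem}

\begin{proof}
Every $f\in K_\infty$ is non-negative, and satisfies
\[
 f(m)^2\le\tfrac12f(x)^2+\tfrac12f(y)^2-\tfrac14d(x,y)^2
\]
whenever $m$ is the midpoint of $[x,y]$. Indeed, for distance functions this is the $\CAT$ inequality, and it passes to pointwise limits. With $a(f):=\inf_Xf^2$, we deduce that
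\begin{equation}\label{eq:strong-convexity}
 d(x,y)^2\le2\big(f(x)^2-a(f)\big)+2\big(f(y)^2-a(f)\big).
\end{equation}
So minimising sequences are Cauchy, and there is a unique minimiser. Equivariance follows from uniqueness.

Let $(x_j)$ be a dense sequence in $X$. The function $a(f)=\inf_jf(x_j)^2$ is Borel. Let $\cen_k(f)$ be the first $x_j$ with $f(x_j)^2<a(f)+1/k$. Each map $\cen_k$ is Borel, and \eqref{eq:strong-convexity} gives $d(\cen_k(f),\cen(f))^2\le2/k$. Hence $\cen$ is Borel.
\end{proof}

\subsection{Proof of Theorem~\ref{introthm:complex}}

We use the following special case of a criterion of Ozawa (\cite[Proposition~11]{Oza06}; see also \cite[Proposition~5.2.1]{BO}).

\begin{prop}\label{prop:ozawa}
Let a countable group $G$ act on a countable set $V$ with exact stabilisers, and by homeomorphisms on a compact Hausdorff space $\Omega$. Suppose that there are maps $\zeta_k$ from $\Omega$ to the probability vectors in $\ell^1(V)$, with Borel coordinates, such that
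\[
 \lim_{k\to\infty}\sup_{\omega\in\Omega}\|h\zeta_k(\omega)-\zeta_k(h\omega)\|_1=0\quad\text{for every }h\in G.
\]
Then $G$ is exact.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{introthm:complex}]
Part (1) follows from Propositions~\ref{prop:complex-descent} and~\ref{prop:main}. In part (2), necessity holds because exactness passes to subgroups. So suppose that the vertex stabilisers are exact. We apply Proposition~\ref{prop:ozawa} to the Stone--\v Cech compactification $\Omega=\beta G$.

Fix an integer $S\ge d_0$, and take the measures $\mu_x$ from Proposition~\ref{prop:main}. For $g\in G$, put
\[
 \nu^g:=g_*\mu_{g^{-1}o}.
\]
This measure is supported in $B(o,2S)$. For $h\in G$, inequality \eqref{eq:l1} gives
\begin{equation}\label{eq:almost-equivariant}
 \|h_*\nu^g-\nu^{hg}\|_1=\|\mu_{g^{-1}o}-\mu_{g^{-1}h^{-1}o}\|_1\le\varepsilon_S(h):=2L\sqrt{3/S}\;d(o,ho).
\end{equation}

The Borel probability measures on $K_{2S}$ form a weak-$*$ compact space. So $g\mapsto\nu^g$ extends to a continuous map $\omega\mapsto\nu^\omega$ from $\beta G$ to this space. As $g\to\omega$, the signed measures $h_*\nu^g-\nu^{hg}$ converge weak-$*$ to $h_*\nu^\omega-\nu^{h\omega}$ on the compact space $K_{2S+d(o,ho)}$. The total variation norm is weak-$*$ lower semicontinuous. Hence \eqref{eq:almost-equivariant} yields
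\[
 \|h_*\nu^\omega-\nu^{h\omega}\|\le\varepsilon_S(h)\quad\text{for all }\omega\in\beta G.
\]

Define
\[
 \zeta_S(\omega)(v):=\int_{K_{2S}}\lambda_v(\cen(f))\,\mathrm d\nu^\omega(f)\quad\text{for }v\in V.
\]
Since $\sum_v\lambda_v=1$, this is a probability vector. Integration of a bounded Borel function on a compact metrisable space is a Borel function of the measure. So Lemma~\ref{lem:centre} shows that $\zeta_S$ has Borel coordinates. Finally, $f\mapsto(\lambda_v(\cen(f)))_{v\in V}$ is an equivariant map to probability vectors. Integration against it is therefore equivariant and does not increase norms. Thus
\[
 \|h\zeta_S(\omega)-\zeta_S(h\omega)\|_1\le\varepsilon_S(h)\quad\text{for all }\omega\in\beta G.
\]
Since $\varepsilon_S(h)\to0$ as $S\to\infty$, Proposition~\ref{prop:ozawa} shows that $G$ is exact.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{introcor:artin}]
An Artin group acts cocompactly, by simplicial isometries, on its Deligne complex with the piecewise Euclidean Moussong metric \cite{CD95}. The vertex stabilisers are conjugates of standard parabolic subgroups of spherical type. These are Helly groups \cite{HuO21}, so they are exact by Corollary~\ref{introcor:groups}. The first statement now follows from Theorem~\ref{introthm:complex}(2). For two-dimensional Artin groups, Charney and Davis proved that the Moussong metric is $\CAT$ \cite[Section~4.4]{CD95}.
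\end{proof}

\end{document}
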